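\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\acts}{\curvearrowright}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Non-reconstructible Markov chains and Bernoulli shifts]{An isomorphism theorem for non-reconstructible Markov chains over free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Bernoulli shift, isomorphism, Markov chain, free group, reconstruction, Kesten--Stigum bound}
\subjclass[2020]{37A35, 60K35}

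\begin{abstract}
We prove that a torus-valued Markov chain with smooth positive transition densities over a finitely generated free group $G$ is isomorphic to a Bernoulli shift whenever it is non-reconstructible and lies strictly below the Kesten--Stigum bound. Under the same two hypotheses, every finite-state chain with a safe symbol, such as a Potts or hard-core model, becomes Bernoulli after taking its product with $[0,1]^G$. This is a version for free groups of the theorem of Friedman and Ornstein. It requires no weak-interaction, monotonicity, or uniqueness assumption.
\end{abstract}
\maketitle

\section{Introduction}

Ornstein theory has two parts. The first says that Bernoulli shifts of equal base entropy are isomorphic. This was proved for $\Z$ by Ornstein \cite{Or70} and for amenable groups by Ornstein and Weiss \cite{OW87}. Following work of Bowen \cite{B12}, it was extended to all countably infinite groups by Seward \cite{S18}. The second part says that many processes with dependent coordinates are Bernoulli shifts in disguise. Its basic example is the theorem of Friedman and Ornstein that mixing Markov chains over $\Z$ are Bernoulli \cite{FO70}.

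Far less of the second part is known for non-amenable groups, where even factors of Bernoulli shifts can fail to be Bernoulli \cite{P06}. Markov chains over free groups are the natural test case \cite{B10,B20}. Let $G$ be free of finite rank $r\ge2$, let $S$ consist of a free basis and its inverses, and set $d=2r-1$. We view $G$ as a tree with edges $\{g,gs\}$. Let $(M,\pi)$ be a standard probability space, and let $p_s:M\times M\to[0,\infty)$, $s\in S$, satisfy $p_{s^{-1}}(a,b)=p_s(b,a)$ and $\int p_s(a,b)\,d\pi(b)=1$. The associated \emph{Markov chain} is the shift-invariant measure $\mu$ on $M^G$ whose marginal on each finite subtree $\Lambda$ is
\begin{equation}\label{eq:chain}
\prod_{\{g,gs\}\subseteq\Lambda}p_s(x_g,x_{gs})\ \prod_{g\in\Lambda}d\pi(x_g).
\end{equation}

We consider two hypotheses. We call $\mu$ \emph{non-reconstructible} if its tail $\sigma$-algebra is trivial. For the second, define $P_g\phi(a)=\E[\phi(x_g)\mid x_{1_G}=a]$ for mean-zero $\phi\in L^2(\pi)$. We say that $\mu$ is \emph{strictly below the Kesten--Stigum bound} if
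$$\sum_{g\in G}\|P_g\|^2<\infty .$$
Suppose for instance that $M$ is finite and all generators have the same reversible transition matrix, with second largest absolute eigenvalue $\theta$. Then this condition reads $d\theta^2<1$. Since non-reconstruction forces $d\theta^2\le1$ \cite{KS66,M04}, the second hypothesis only excludes the case of equality. When $d\theta^2>1$, the Koopman representation on mean-zero functions is not weakly contained in the regular representation \cite{H79}, so the chain is not a factor of any Bernoulli shift (see also \cite{L17}).

The difficulty is that under these hypotheses correlations need not be summable, and $\mu$ need not be the only Gibbs measure for its specification. Even for the Ising chain, it was long open whether non-reconstruction makes $\mu$ a \emph{factor} of a Bernoulli shift \cite{L17}. Nam, Sly, and Zhang proved this for large $d$ and small $d\theta^2$ \cite{NSZ22}, and a recent preprint of OpenAI proves it for all $d\theta^2\le1$ \cite{OAI1}. We construct isomorphisms, and we do so for general chains.

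Write $\U$ for the Bernoulli shift $G\acts([0,1]^G,\mathrm{Leb}^G)$. Call a chain \emph{smooth} if $M=(\R/\Z)^k$ and both the density of $\pi$ and the functions $p_s$ are smooth and strictly positive.

\begin{thm}\label{thm:smooth}
Let $\mu$ be a smooth Markov chain over $G$. If $\mu$ is non-reconstructible and strictly below the Kesten--Stigum bound, then $G\acts(M^G,\mu)$ is isomorphic to the Bernoulli shift $\U$.
\end{thm}

When $M$ is finite we assume that $\pi$ has full support. A \emph{safe symbol} is an element $o\in M$ with $p_s(o,b)>0$ for all $s$ and $b$. The hard-core model has one, as does every chain with positive transition probabilities. Call an action \emph{stably Bernoulli} if its product with $\U$ is isomorphic to $\U$.

\begin{thm}\label{thm:finite}
Let $\mu$ be a finite-state Markov chain over $G$ with a safe symbol. If $\mu$ is non-reconstructible and strictly below the Kesten--Stigum bound, then $G\acts(M^G,\mu)$ is stably Bernoulli. In particular, it is a direct factor of a Bernoulli shift.
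\end{thm}

The ferromagnetic $q$-state Potts chain copies a symbol across each edge with probability $\theta\in[0,1)$ and otherwise draws a uniform symbol. It is non-reconstructible for $d\theta^2\le1$ when $q=2$ \cite{BRZ95} and when $q=4$ \cite{OAI2}. In these cases we obtain a sharp threshold.

\begin{cor}
For $q\in\{2,4\}$, the ferromagnetic Potts chain is stably Bernoulli if $d\theta^2<1$, and is not stably Bernoulli if $d\theta^2>1$.
\end{cor}

We do not show that the factor $\U$ can be cancelled in Theorem \ref{thm:finite}, so the classification of finite-state chains up to isomorphism is not completed here.

\subsection*{Outline}
Section \ref{sec:reduce} deduces Theorem \ref{thm:finite} from Theorem \ref{thm:smooth}. To prove the latter, we join $\pi^G$ to $\mu$ by a path of chains and move along this path by an equivariant flow. Section \ref{sec:poincare} proves a Poincar\'e inequality. Section \ref{sec:block} contains the key step: the motion of one coordinate can be passed to distant coordinates with arbitrarily small $\ell^2$-norm, in \emph{every} configuration. We assemble a vector field in Section \ref{sec:field} and integrate it in Section \ref{sec:iso}. Section \ref{sec:discuss} describes the sources of our methods and what is left open.

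\section{Reduction to smooth chains}\label{sec:reduce}

We identify an invariant process with the action it generates.

\begin{lem}\label{lem:absorb}
Let $(\xi,\zeta)$ be a jointly invariant pair of processes such that the variables $\zeta_g$, $g\in G$, are conditionally independent given $\xi$. Then $(\xi,\zeta)\times\U\cong\xi\times\U$.
\end{lem}

\begin{proof}
Let $(u_g)$ be the coordinates of $\U$. Given $\xi$, the law of $(\zeta_{1_G},u_{1_G})$ is atomless. So it admits an isomorphism with Lebesgue measure that depends measurably on $\xi$. Apply the translates of this isomorphism at all $g\in G$.
\end{proof}

The lemma also covers variables indexed by edges: for $s$ in the basis, assign the edge $\{g,gs\}$ to $g$.

\begin{prop}
Theorem \ref{thm:smooth} implies Theorem \ref{thm:finite}.
\end{prop}

\begin{proof}
Let $x$ be a chain as in Theorem \ref{thm:finite}. We pass from $x$ to edge labels $\ell$, and from $\ell$ to a smooth chain $\psi$.

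Set $c(o)=1$ and $c(a)=\epsilon$ for $a\ne o$. Call $(a',b')$ \emph{compatible} with $(a,b)$ if $a\in\{o,a'\}$ and $b\in\{o,b'\}$. The triangular system
$$\sum_{(a',b')\text{ compatible with }(a,b)}\omega_s(a',b')=c(a)c(b)p_s(a,b)$$
determines $\omega_s$. We have $\omega_s(a,b)=\epsilon^2p_s(a,b)$ when $a,b\ne o$, and all other values of $\omega_s$ are positive once $\epsilon$ is small. The \emph{labels} of an edge $(g,gs)$ are the pairs at which $\omega_s>0$, with the convention that reversing an edge reverses its label. Given $x$, label the edges independently, choosing among the labels compatible with $(x_g,x_{gs})$ with probability proportional to $\omega_s$.

For a finite subtree $\Lambda$, the joint law of $x_\Lambda$ and the labels of all edges meeting $\Lambda$ is
$$\prod_{g\in\Lambda}\Big(\pi(x_g)c(x_g)^{-2r}\prod_{s\in S}1\big[x_g\in\{o,a_{g,s}\}\big]\Big)\prod_{\text{edges in }\Lambda}\omega_s(\ell_{g,gs})\prod_{\text{edges leaving }\Lambda}\bar\omega_s(\ell_{g,gs}).$$
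Here $a_{g,s}$ is the first entry of $\ell_{g,gs}$, and $\bar\omega_s(a',b')=\omega_s(a',b')\sum_{b\in\{o,b'\}}\pi(b)/c(b)$. Hence the $x_g$ are conditionally independent given $\ell$. Summing over $x_g$ replaces the factor at $g$ by a function $q$ of the $2r$ labels around $g$, and $q\ge\pi(o)>0$.

For each type of edge, choose smooth positive functions $\phi_\ell,\phi'_\ell$ on $\R/\Z$, indexed by its labels, so that the matrix $(\int\phi_\ell\phi'_{\ell'})$ is close to the identity. Applying the inverses of these matrices to $q$, one in each variable, gives a function $q'$ that is still positive. Thus $Q(\alpha)=\sum q'((\ell_s)_{s})\prod_s\phi'_{\ell_s}(\alpha_s)$ is smooth and positive on $(\R/\Z)^S$, and
$$\int Q(\alpha)\prod_s\phi_{\ell_s}(\alpha_s)\,d\alpha=q((\ell_s)_s).$$
Given $(x,\ell)$, choose the $\psi_g\in(\R/\Z)^S$ independently, with densities proportional to $Q(\alpha)\prod_s\phi_{\ell_{g,gs}}(\alpha_s)$. The factors $q$ cancel in the joint law of $(\ell,\psi)$. So the labels are conditionally independent given $\psi$. Put $u_s=\sum_\ell\omega_s(\ell)\,\phi_\ell\otimes\phi_\ell$ and $\bar u_s=\sum_\ell\bar\omega_s(\ell)\phi_\ell$. Summing over the labels shows that $\psi$ has the form \eqref{eq:chain}, with one-site density and transition densities
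$$Q(\alpha)\prod_s\bar u_s(\alpha_s)\qquad\text{and}\qquad\frac{u_s(\alpha_s,\beta_{s^{-1}})}{\bar u_s(\alpha_s)\,\bar u_{s^{-1}}(\beta_{s^{-1}})}.$$
So $\psi$ is a smooth chain, and Lemma \ref{lem:absorb} gives $x\times\U\cong\ell\times\U\cong\psi\times\U$.

It remains to check the two hypotheses for $\psi$. Let $f,f'$ be $L^2$ functions of $\psi_A,\psi_{A'}$, where $\dist(A,A')\ge2$. They are conditionally independent given $x$, so $\Cov(f,f')=\Cov(\E[f|x],\E[f'|x])$. These conditional expectations depend only on the restrictions of $x$ to the $1$-neighborhoods of $A$ and $A'$. Taking $A$ finite and $A'$ the complement of a large ball shows that $\psi$ has trivial tail. Now take $A=\{1_G\}$ and $A'=\{g\}$, where $g=sg's'$ is reduced and $|g|\ge3$. The Markov property of $x$ bounds the norm of the operator $P_g$ for $\psi$ by that of $P_{g'}$ for $x$. So Theorem \ref{thm:smooth} applies, and $\psi\times\U\cong\U\times\U\cong\U$.
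\end{proof}

\section{Two consequences of non-reconstruction}\label{sec:poincare}

From now on $\mu$ is as in Theorem \ref{thm:smooth}. For $t\in[0,1]$ let $\mu_t$ be the chain with marginal $\pi$ and transition densities $p^t_s=1-t+tp_s$. Thus $\mu_0=\pi^G$ and $\mu_1=\mu$. Expectations refer to $\mu_t$. A \emph{cylinder function} is a smooth function of finitely many coordinates, and $\nabla_h$ is the gradient in $x_h$. In this section and the next, $C$ denotes constants depending only on $\mu$.

For an oriented edge $e=(e^-,e^+)$, let $H(e)$ be the component of $e^+$ after $e$ is deleted. Its complement is $H(\bar e)$, where $\bar e$ is the reversed edge. The \emph{depth} of a vertex of $H(e)$ is its distance from $e^+$, and $H_n(e)$ is the set of vertices of depth $n$.

For $n\ge1$, let $L_{e,n}$ be the conditional density of $x_{e^+}$ given $x_{H_n(e)}$, with respect to $\pi$. Equivalently, $L_{e,n}(a)$ is the density of $x_{H_n(e)}$ given $x_{e^+}=a$, with respect to its unconditional law. By Bayes' rule it is a normalized product of $d$ averages of functions $p^t_s(\cdot,b)$. Therefore
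\begin{equation}\label{eq:L}
C^{-1}\le L_{e,n}\le C,\qquad|\nabla_aL_{e,n}|\le C.
\end{equation}
Set $\chi_n=\sup_t\max_e\E\|L_{e,n}-1\|^2_{L^2(\pi)}$.

\begin{lem}\label{lem:decay}
The numbers $\chi_n$ decay exponentially. Moreover $\|L_{e,n}-1\|_\infty\to0$ in probability.
\end{lem}

\begin{proof}
One samples $\mu_t$ by keeping each edge with probability $t$ and placing independent copies of $\mu$ on the components. By Jensen's inequality, the supremum defining $\chi_n$ is therefore attained at $t=1$, and we take $t=1$. Tail triviality gives $\int\phi\,(L_{e,n}-1)\,d\pi\to0$ in $L^2$ for each $\phi\in L^2(\pi)$. By \eqref{eq:L}, the $L_{e,n}$ lie in a fixed compact subset of $C(M)$. It follows that $\chi_n\to0$, and this implies the last assertion for all $t$.

Fix $m$ with $\sum_{|g|=m}\|P_g\|^2\le1/8$. Enumerate $H_m(e)$ as $v_i=e^+g_i$. Let $\xi_i$ consist of the coordinates $n$ levels below $v_i$, and let $1+\delta_i$ be the conditional density of $x_{v_i}$ given $\xi_i$. Let $\mathbb Q$ be the product of the laws of the $\xi_i$. Under $\mathbb Q$ the $\delta_i$ are independent and centered. The density of $(x_{e^+},\xi)$ with respect to $\pi\otimes\mathbb Q$ is
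$$Z(a)=\E\Big[\prod_i\big(1+\delta_i(x_{v_i})\big)\ \Big|\ x_{e^+}=a\Big],$$
where the functions $\delta_i$ are held fixed. Let $\bar Z=\int Z\,d\pi\ge C_m^{-1}$, and let $U=\sum_iP_{g_i}\delta_i$, which has $\pi$-mean zero. The joint density of the $x_{v_i}$ given $x_{e^+}$ is at most $C_m$. Expanding the product thus gives, with norms in $L^2(\pi)$,
$$\|Z-\bar Z-U\|+|\bar Z-1|\le C_m\sum_{i\ne j}\|\delta_i\|\|\delta_j\|.$$
Since $\E_{\mathbb Q}\|U\|^2\le\chi_n/8$ and the $\delta_i$ are bounded and independent, we obtain
$$\E\|L_{e,n+m}-1\|^2=\E_{\mathbb Q}\frac{\|Z-\bar Z\|^2}{\bar Z}\le\frac{\chi_n}4+C_m\chi_n^{3/2}.$$
Hence $\chi_{n+m}\le\chi_n/2$ for all large $n$.
\end{proof}

The next proof follows Martinelli, Sinclair, and Weitz \cite{MSW04}.

\begin{lem}\label{lem:poincare}
For every nonempty subtree $\Lambda$, finite or infinite, and every cylinder function $f$,
$$\Var(f\mid x_\Lambda)\le C\,\E\Big[\sum_{h\notin\Lambda}|\nabla_hf|^2\ \Big|\ x_\Lambda\Big].$$
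\end{lem}

\begin{proof}
Given $x_\Lambda$, the components of the complement are independent. By the Efron--Stein inequality we may assume that the complement is a single set $H(e)$. We work conditionally on $x_\Lambda$.

For $v\in H(e)$, let $T_v$ consist of $v$ and its descendants, and let $T_{v,j}$ be the part at distance $j$ from $v$. For $j\ge-1$, let $f_{v,j}$ be the conditional expectation of $f$ given all coordinates outside $\bigcup_{i>j}T_{v,i}$. Put $V_v=\E(f_{v,0}-f_{v,-1})^2$. Only finitely many $V_v$ are nonzero. The coordinates in $T_{v,j}$ are independent given the preceding ones, so the Efron--Stein and Jensen inequalities give
\begin{equation}\label{eq:levels}
\E(f_{v,j}-f_{v,j-1})^2\le\sum_{h\in T_{v,j}}V_h.
\end{equation}
In particular $\Var f\le\sum_vV_v$.

Fix $v$ and $m\ge1$, and condition on the coordinates outside $T_v$. Let $F=f_{v,m}-f_{v,-1}$ and $F'=\E[F\mid x_{T_{v,m}}]$. The Poincar\'e inequality on a torus of fixed dimension gives
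$$\E(F-F')^2\le C_m\sum_{j<m}\sum_{h\in T_{v,j}}\E|\nabla_hf|^2,$$
because for these $h$ the function $\nabla_hF$ is a conditional expectation of $\nabla_hf$. Next let $\mathbb Q$ be the unconditional law of $x_{T_{v,m}}$, and let $L$ be the corresponding density in \eqref{eq:L}. Up to an additive constant, $\E[F'\mid x_v=a]$ equals $\int F'\,(L(a)-1)\,d\mathbb Q$. Our conditioning changes the laws of $x_v$ and $x_{T_{v,m}}$ by factors between $C^{-1}$ and $C$. So Cauchy--Schwarz gives $\Var(\E[F'\mid x_v])\le C\chi_m\E F^2$. Averaging, and using \eqref{eq:levels},
$$V_v\le C_m\sum_{j<m}\sum_{h\in T_{v,j}}\E|\nabla_hf|^2+C\chi_m\sum_{j\le m}\sum_{h\in T_{v,j}}V_h.$$
When we sum over $v$, each $h$ appears at most $m+1$ times. By Lemma \ref{lem:decay} we can choose $m$ with $C\chi_m(m+1)\le1/2$, and the result follows.
\end{proof}

\section{Moving one coordinate}\label{sec:block}

Let $K(e)=H_1(e)\cup\dots\cup H_n(e)$. Fix $t$, $e$, and $a\in M$, and let $\nu$ be the law of $x_{K(e)}$ given $x_{e^+}=a$. The response of level $n$ to a change in $a$ is measured by
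$$Y=\nabla_a\log L_{e,n}(a).$$
This is a function of $x_{H_n(e)}$ with $|Y|\le C$ and $\int Y\,d\nu=0$. It is small with high probability, but it need not be small everywhere. We first show that it can be large only if many separate subtrees behave atypically.

Given $m<n$ and $\delta>0$, let $v_i$ run over $H_m(e)$, and let $L_i$ be the conditional density of $x_{v_i}$ given its descendants in $H_n(e)$. Call $i$ \emph{atypical} if $\|L_i-1\|_\infty>\delta$. Let $N$ be the number of atypical indices.

\begin{lem}\label{lem:few}
For every $j\ge1$ there are $m$ and $\delta$, independent of $n$ and $a$, such that $|Y|\le1/j$ whenever $N\le j$.
\end{lem}

\begin{proof}
Let $y=x_{H_1(e)}$ and $F(y)=\E[\prod_iL_i(x_{v_i})\mid y]$, with the functions $L_i$ held fixed. Then $L_{e,n}(a)$ is proportional to $\E[F(y)\mid x_{e^+}=a]$, so $|Y|\le C(\max F/\min F-1)$. Deleting the typical factors changes $F$ by a factor between $(1-\delta)^{d^m}$ and $(1+\delta)^{d^m}$. As $\delta$ is chosen after $m$, it suffices to treat a product of at most $j$ factors.

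The number of ancestors of the corresponding $v_i$ at a given depth is non-decreasing in the depth and is at most $j$. So it is constant on an interval $[m_1,m_2]\subseteq[1,m]$ with $m_2-m_1\ge m/j-1$. Between these depths the ancestors form disjoint paths. The transition densities are bounded above and below, so by Doeblin's argument the transition density along a path tends uniformly to $1$ as its length grows. Hence the joint density of the ancestors at depth $m_2$, given $y$, tends uniformly to $1$ as $m\to\infty$. Since $F(y)$ is the integral of one positive function against this density, $\max F/\min F\to1$.
\end{proof}

\begin{lem}\label{lem:L1}
For every $\epsilon>0$ and all sufficiently large $n$, the following holds for all $a$ and all smooth $f$ on $M^{K(e)}$:
$$\Big|\int fY\,d\nu\Big|\le\epsilon\int|\nabla f|\,d\nu.$$
Here $|\nabla f|$ is the Euclidean norm of the full gradient.
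\end{lem}

\begin{proof}
Fix $j$ and take $m,\delta$ from Lemma \ref{lem:few}. Let $A_i$ be the event that $i$ is atypical, and let $\E_i$ denote conditional expectation given all coordinates except the strict descendants of $v_i$. By \eqref{eq:L} and Lemma \ref{lem:decay}, $\E_i1_{A_i}\le d^{-m}$ everywhere once $n$ is large. For smooth $u$ we have
$$\int_{A_i}u^2\,d\nu\le2\int(u-\E_iu)^2\,d\nu+2d^{-m}\int u^2\,d\nu.$$
The subtrees below the $v_i$ are disjoint, so summing and applying Lemma \ref{lem:poincare} yields
\begin{equation}\label{eq:count}
\int Nu^2\,d\nu\le C\int|\nabla u|^2\,d\nu+2\int u^2\,d\nu.
\end{equation}

Let $(T_\tau)$ be the symmetric diffusion semigroup with Dirichlet form $\int|\nabla u|^2d\nu$. We use the following estimate of Ledoux \cite[\S5]{Le04}. If $\nu=e^{-U}dx$ is a probability measure on a flat torus and $\operatorname{Hess}U\ge-C_0$, then
$$\|u-T_\tau u\|_{L^1(\nu)}\le C\sqrt\tau\int|\nabla u|\,d\nu\qquad(0<\tau\le1),$$
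where $C$ depends only on $C_0$. Our $U$ is a sum of smooth nearest-neighbor terms on a graph of bounded degree, so $C_0$ does not depend on $n$.

Let $A$ have smooth boundary and $\nu(A)\le1/2$, and let $\Per A$ be its $\nu$-weighted perimeter. Put $u=T_\tau1_A$ and $\Delta_\tau=\|1_A-u\|_1$. By smooth approximation, $\Delta_\tau\le C\sqrt\tau\Per A$. We have $\|1_A-u\|_2^2\le\Delta_\tau$ and $\langle1_A,(1-T_\tau)1_A\rangle\le\Delta_\tau$. The latter inequality has two consequences. With $\tau=1$, the spectral gap from Lemma \ref{lem:poincare} gives $\nu(A)\le C\Per A$. For general $\tau$, the spectral theorem and the bound $\xi e^{-2\xi}\le1-e^{-\xi}$ give $\int|\nabla u|^2d\nu\le\Delta_\tau/\tau$. Now take $\tau=1/j$. By \eqref{eq:count},
$$\nu(A\cap\{N>j\})\le2\Delta_\tau+\frac Cj\Big(\frac{\Delta_\tau}\tau+\nu(A)\Big)\le\frac C{\sqrt j}\Per A.$$
Together with Lemma \ref{lem:few}, this gives $|\int_AY\,d\nu|\le Cj^{-1/2}\Per A$. As $Y$ has mean zero, the restriction $\nu(A)\le1/2$ can be dropped. Integrate over the superlevel sets of $f$, using Sard's theorem and the coarea formula, and take $j$ large.
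\end{proof}

The dual of this $L^1$ inequality is a pointwise bound.

\begin{prop}\label{prop:block}
Let $t_0\in[0,1]$. There are $n\ge2$, a compact interval $I$ that is a neighborhood of $t_0$ in $[0,1]$, and a $G$-equivariant family of $k\times k$ matrices $w_{e,h}$, $h\in K(e)$, with the following properties.
\begin{enumerate}
\item[\rm(i)] Each $w_{e,h}$ is a smooth function of $t\in I$ and the coordinates in $\{e^+\}\cup K(e)$.
\item[\rm(ii)] $\sum_{h\in H_n(e)}\|w_{e,h}\|^2\le1/16$ everywhere.
\item[\rm(iii)] For every smooth function $f$ of these coordinates,
$$\nabla_{e^+}\E[f\mid x_{e^+}]=\E\Big[\nabla_{e^+}f+\sum_{h\in K(e)}w_{e,h}^{\mathsf T}\nabla_hf\ \Big|\ x_{e^+}\Big].$$
\end{enumerate}
\end{prop}

\begin{proof}
Choose $\epsilon$ with $9k\epsilon^2\le1/16$, and choose $n$ so that Lemma \ref{lem:L1} holds at $t_0$ for each of the $2r$ orbits of oriented edges. We treat one representative $e$ of each orbit, and one coordinate direction $\partial$ in the variable $a$ at a time. This produces one column of each $w_{e,h}$. Let $\rho$ and $\bar\rho$ be the Lebesgue densities of $x_{K(e)}$ and $x_{H_n(e)}$ given $x_{e^+}=a$. Below, $\Delta^{-1}$ inverts the Laplacian on mean-zero functions on a torus.

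Fix $a_0$. Apply Lemma \ref{lem:L1} to functions of $x_{H_n(e)}$. The Hahn--Banach theorem then gives a measurable vector field $J$ on $M^{H_n(e)}$ with $|J|\le\epsilon\bar\rho_{a_0,t_0}$ and $\dv J=-\partial\bar\rho_{a_0,t_0}$ in the sense of distributions. For a mollifier $\phi$, set
$$J_{a,t}=J*\phi-\nabla\Delta^{-1}\big(\partial\bar\rho_{a,t}-(\partial\bar\rho_{a_0,t_0})*\phi\big).$$
This field is jointly smooth and has divergence $-\partial\bar\rho_{a,t}$. If $\phi$ is concentrated enough, then $|J_{a,t}|\le3\epsilon\bar\rho_{a,t}$ for $(a,t)$ near $(a_0,t_0)$. A finite partition of unity in $a$ gives a field with the same properties for all $a$ and all $t$ near $t_0$. Put $w=J_{a,t}/\bar\rho_{a,t}$. This defines the components on $H_n(e)$, and (ii) holds.

The function $\partial\rho+\dv_{H_n(e)}(\rho w)$ integrates to zero over the coordinates in $K(e)\setminus H_n(e)$. Define the remaining components of $w$ by applying $-\rho^{-1}\nabla\Delta^{-1}$ to it in those coordinates. Then $\partial\rho+\dv(\rho w)=0$, and (iii) follows by integration by parts.
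\end{proof}

\section{The vector field}\label{sec:field}

Fix $n$, $I$, and $w$ as in Proposition \ref{prop:block}, and set $w_{e,e^+}=\mathrm{Id}$. Constants may now depend on these choices, but they are uniform in $t\in I$.

Write $e'\to e$ if $e$ lies in $H(e')$, points away from $e'$, and has $e^+\in H_n(e')$. Every edge has $D=d^n$ successors and $D$ predecessors. For a family $\xi$ of vectors in $\R^k$ indexed by oriented edges, define
$$(W\xi)_e=\sum_{e'\to e}w_{e',e^+}\,\xi_{e'},\qquad(V\xi)_h=\sum_{e\,:\ h\in H(e)\text{ has depth}<n}w_{e,h}\,\xi_e.$$
For $e=(g,gs)$, with $a=x_{e^-}$ and $b=x_{e^+}$, and writing $\pi$ also for its density, let
$$\sigma_e=-\frac{\nabla_b\Delta_b^{-1}\big[\pi(b)(p_s(a,b)-1)\big]}{2\pi(b)p^t_s(a,b)}.$$
Since $\int(p_s(a,b)-1)\,d\pi(a)=0$, we have
\begin{equation}\label{eq:centered}
\E[\sigma_e\mid x_{H(e)}]=0.
\end{equation}
Set $b^N=\sum_{i=0}^NVW^i\sigma$. Each term of $b^N_h$ is some $\sigma_e$ with $h\in H(e)$, multiplied by a matrix that depends only on $x_{H(e)}$. If $\Lambda$ is a finite subtree containing $h$ but not $e^-$, then $\Lambda\subseteq H(e)$, and by \eqref{eq:centered} this term has conditional mean zero given $x_\Lambda$. Therefore
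$$b^\Lambda_h=\E[b^N_h\mid x_\Lambda],\qquad h\in\Lambda,$$
does not depend on $N$ once $N$ is large. This defines a smooth time-dependent vector field $b^\Lambda$ on $M^\Lambda$.

\begin{lem}\label{lem:continuity}
For every smooth function $f$ of $x_\Lambda$, we have $\frac d{dt}\int f\,d\mu_t=\int b^\Lambda\cdot\nabla f\,d\mu_t$.
\end{lem}

\begin{proof}
Set $\mathcal D_ef=0$ if $H(e)$ misses $\Lambda$, and recursively
$$\mathcal D_ef=\sum_{h\in H(e)\text{ of depth}<n}w_{e,h}^{\mathsf T}\nabla_hf+\sum_{e\to e'}w_{e,e'^+}^{\mathsf T}\mathcal D_{e'}f.$$
Let $\E_e$ integrate out the coordinates in $H(e)\setminus\{e^+\}$. Then $\nabla_{e^+}\E_ef=\E_e\mathcal D_ef$. To see this, first integrate out the coordinates of depth greater than $n$, apply Proposition \ref{prop:block}(iii) to the result, and use induction for the derivatives at depth $n$. Integration by parts in $x_{e^+}$ now gives
$$\E[\sigma_e\cdot\mathcal D_ef]=\E[\sigma_e\cdot\nabla_{e^+}\E_ef]=\tfrac12\E\big[f\,\partial_t\log p^t_s(x_{e^-},x_{e^+})\big].$$
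Sum over the oriented edges of $\Lambda$. The left sides add up to $\E[b^\Lambda\cdot\nabla f]$, and by \eqref{eq:chain} the right sides add up to $\frac d{dt}\E f$.
\end{proof}

The fields $b^N$ and their derivatives need not be bounded uniformly in $N$. We control them by random variables with exponential tails. If $e'=e_0\to\dots\to e_i=e$, let $A_i(e',e)=\prod_{l<i}\|w_{e_l,e_{l+1}^+}\|$. If there is no such sequence, let $A_i(e',e)=0$. This function depends only on $x_{H(e')}$. Proposition \ref{prop:block}(ii) gives the first inequality below. The second follows from it by invariance, since $G$ acts freely on oriented edges with $2r$ orbits:
\begin{equation}\label{eq:rows}
\sum_eA_i(e',e)^2\le16^{-i},\qquad\sum_{e'}\E A_i(e',e)^2\le2r\cdot16^{-i}.
\end{equation}
Define
$$y_e=\sum_{i\ge0}|(W^i\sigma)_e|,\qquad\hat y_e=1+\sum_{e'\to e}y_{e'},\qquad z_e^2=\sum_{i\ge0}9^i\sum_{e'}A_i(e',e)^2\,\hat y_{e'}^2.$$
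The variables $y_e$ and $z_e$ depend only on the coordinates in $H(\bar e)\cup\{e^+\}$, and
\begin{equation}\label{eq:rec}
y_e\le C+\sum_{e'\to e}A_1(e',e)\,y_{e'},\qquad z_e\le\hat y_e+3\sum_{e'\to e}A_1(e',e)\,z_{e'}.
\end{equation}

\begin{lem}\label{lem:exp}
There is $c>0$ such that $\E\exp(cz_e)\le C$ for all $e$ and all $t\in I$.
\end{lem}

\begin{proof}
We repeatedly use the following fact. As $e'$ runs over the $i$-step predecessors of $e$, the sets $H(\bar e')$ are disjoint and contain none of the vertices $e'^+$. So the pairs $(y_{e'},z_{e'})$ are independent given the coordinates outside these sets.

\emph{Step 1: $\E y_e^2\le C$.} The term of $(W^i\sigma)_e$ that comes from $\sigma_{e'}$ depends only on coordinates within distance $n$ of the geodesic from $e'^+$ to $e^+$. Consider the terms from $e'$ and $e''$, where $\dist(e'^+,e''^+)>2n$. The second depends only on $x_{H(e')}$, so by \eqref{eq:centered} the two are orthogonal. Thus each term is orthogonal to all but boundedly many others, and \eqref{eq:rows} gives $\E|(W^i\sigma)_e|^2\le C16^{-i}$.

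\emph{Step 2: all moments are bounded.} We treat $\xi=y$ first and $\xi=z$ afterwards. By \eqref{eq:rec},
$$\xi_e\le F_e+3\sum_{e'\to e}A_1(e',e)\,\xi_{e'},$$
where $F_e$ depends only on $x_{H(\bar e)}$ and has bounded moments of every order. This inequality persists if the series defining $\xi$ is truncated in $i$. So we may assume that all moments of $\xi$ are finite, provided our bounds do not depend on the truncation. Let
$$m_j=\max_e\E\xi_e^j,\qquad m_j^*=\max_e\big\|\E[\xi_e^j\mid x_{H(e)}]\big\|_\infty.$$
We have $\xi_e\le F_e+\sum_{e'\to e}\xi_{e'}$, and the right side depends only on $x_{H(\bar e)}$. Conditioning on $x_{H(e)}$ changes the law of $x_{H(\bar e)}$ by a bounded factor. Hence $m_j^*\le C_j(1+m_j)$.

The first moment is bounded. For $y$ this is Step 1. For $z$, conditioning on $x_{H(e')}$ and using the result for $y$ gives $\E z_e^2\le C\sum_i(9/16)^i$. Now let $j\ge2$ and assume the lower moments are bounded. Iterating $i$ times,
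$$\xi_e\le F^{(i)}_e+\Sigma,\qquad\Sigma=3^i\sum_{e'}A_i(e',e)\,\xi_{e'},$$
where $\|F_e^{(i)}\|_{L^j}\le C_{i,j}$. Expand $\Sigma^j$. By conditional independence and induction, the terms involving two or more edges $e'$ contribute at most $C_{i,j}$ to its mean. By conditioning on $x_{H(e')}$ and using \eqref{eq:rows}, the others contribute at most $2r(3/4)^{ij}m_j^*$. So
$$m_j\le C_{i,j}+C_j(3/4)^{ij}(1+m_j).$$
Taking $i$ large bounds $m_j$, and hence $m_j^*$.

\emph{Step 3: exponential moments.} Let $X_e=y_e+z_e/4$. Since $A_1\le1/4$ everywhere, \eqref{eq:rec} gives
$$X_e\le\frac34\Big(C_0+\sum_{e'\to e}X_{e'}\Big).$$
Let $c_j=\max_e\|\E[X_e^j\mid x_{H(e)}]\|_\infty/j!$, which is finite by Step 2. Conditional independence gives
$$c_j\le\Big(\frac34\Big)^j\sum_{j_0+\dots+j_D=j}C_0^{j_0}c_{j_1}\cdots c_{j_D}.$$
Choose $j_*$ so that $(3/4)^j(j+1)^D\le1/2$ for $j\ge j_*$. Choose $C_1\ge C_0$ so that $c_j\le C_1^j$ for $j<j_*$. For $j\ge j_*$, the $D$ terms containing $c_j$ contribute at most $c_j/2$ to the right side, and by induction the rest contribute at most $C_1^j/2$. Thus $c_j\le C_1^j$ for all $j$, and we may take $c=1/(8C_1)$.
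\end{proof}

Let $\lambda=2^{1/n}$. For a family $a$ indexed by vertices, put $\|a\|_\lambda^2=\sum_h\lambda^{2|h|}|a_h|^2$. For families indexed by oriented edges, use the weights $\lambda^{2|e^+|}$. Let $B_R$ be the ball of radius $R$ about $1_G$, and let $Z_R=\max\{z_e:|e^+|\le R+2n\}$.

\begin{lem}\label{lem:gradient}
If $a=(a_h)$ is a constant family of vectors supported in $B_R$, then for every $N$
$$\|\nabla(a\cdot b^N)\|_\lambda\le CZ_R\|a\|_\lambda.$$
\end{lem}

\begin{proof}
Put $\alpha_e=\sum_{\dist(h,e^+)\le n}|a_h|$ and $\beta_e=\sum_{i\ge0}\sum_{e'}A_i(e,e')\alpha_{e'}$. The function $a\cdot b^N$ is a sum of terms
$$a_h\cdot w_{e_i,h}\,w_{e_{i-1},e_i^+}\cdots w_{e_0,e_1^+}\,\sigma_{e_0}.$$
A derivative in $x_g$ falls on a factor $\sigma_e$, $w_{e',e^+}$, or $w_{e,h}$ with $\dist(e^+,g)\le2n$. In the last two cases, first sum the factors to its right, obtaining a vector of norm at most $y_{e'}$ or $y_e$. Then bound the factors to its left by their norms. As $y_e\le C\hat y_e$, we get
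$$|\nabla_g(a\cdot b^N)|\le C\sum_{\dist(e^+,g)\le2n}\hat y_e\beta_e.$$
So it suffices to prove $\|\hat y\beta\|_\lambda\le CZ_R\|\alpha\|_\lambda$.

Call $e$ \emph{outward} if $|e^+|>|e^-|$ and \emph{inward} otherwise, and split $\beta=\beta^{\rm out}+\beta^{\rm in}$ accordingly. We have $\beta_e=\alpha_e+\sum_{e\to e'}A_1(e,e')\beta_{e'}$. The successors of an outward edge are outward and farther from $1_G$, and distinct outward edges have disjoint sets of successors. So $\beta^{\rm out}$ vanishes for $|e^+|>R+n$, and Cauchy--Schwarz gives $\|\beta^{\rm out}\|_\lambda\le\|\alpha\|_\lambda+\frac14\|\beta^{\rm out}\|_\lambda$. Since $\hat y_e\le z_e$, this settles the outward part.

For inward $e$, let $\gamma_e=\alpha_e+\sum_{e\to e'}A_1(e,e')\beta^{\rm out}_{e'}$. Then $\gamma_e=0$ for $|e^+|>R+2n$, and $\|\gamma\|_\lambda\le C\|\alpha\|_\lambda$. An inward edge $e$ has at most one inward $i$-step successor $e'$, and $\lambda^{|e^+|}=2^i\lambda^{|e'^+|}$. Put $\beta^{(i)}_e=A_i(e,e')\gamma_{e'}$, or $\beta^{(i)}_e=0$ if there is no such $e'$. Then $\beta^{\rm in}=\sum_i\beta^{(i)}$ and
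$$\|\hat y\beta^{(i)}\|_\lambda^2\le\sum_{e'\text{ inward}}\lambda^{2|e'^+|}\gamma_{e'}^2\cdot4^i\sum_eA_i(e,e')^2\hat y_e^2\le\Big(\frac49\Big)^iZ_R^2\|\gamma\|_\lambda^2.$$
Taking square roots and summing over $i$ completes the proof.
\end{proof}

\section{The isomorphism theorem}\label{sec:iso}

For a finite subtree $\Lambda$ and $s,t\in I$, let $\Phi^\Lambda_{s,t}$ be the flow of $b^\Lambda$ from time $s$ to time $t$. It is a diffeomorphism of $M^\Lambda$ with inverse $\Phi^\Lambda_{t,s}$. By Lemma \ref{lem:continuity}, it carries the marginal of $\mu_s$ to that of $\mu_t$.

\begin{prop}\label{prop:cauchy}
There is $\eta>0$ such that the following holds for all $s,t\in I$ with $|s-t|\le\eta$. If $f$ is a smooth function of $x_{1_G}$, $R\ge1$, and $\Lambda$ is a finite subtree containing $B_R$, then
$$\big\|f\circ\Phi^\Lambda_{s,t}-f\circ\Phi^{B_R}_{s,t}\big\|_{L^2(\mu_s)}\le C_fR\lambda^{-R/2}.$$
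\end{prop}

\begin{proof}
Write $B=B_R$, and take $N$ large enough to define both $b^\Lambda$ and $b^B$. Let $\Theta_\tau=\E[Z_R^2\mid x_B]^{1/2}$, computed at time $\tau$. For constant $a$ supported in $B$, Lemmas \ref{lem:poincare} and \ref{lem:gradient} give
\begin{equation}\label{eq:var}
\Var(a\cdot b^N\mid x_B)\le C\lambda^{-2R}\Theta_\tau^2\|a\|_\lambda^2.
\end{equation}
For $h\in B$, differentiation under the integral sign gives
$$\nabla_h(a\cdot b^B)=\E[\nabla_h(a\cdot b^N)\mid x_B]+\Cov(a\cdot b^N,Y_h\mid x_B),$$
where $Y_h$ is the sum of $\nabla_h\log p^\tau$ over the edges leaving $B$ at $h$. Given $x_B$, the $Y_h$ are bounded, centered, and independent. So the squares of these covariances sum to at most $C\Var(a\cdot b^N\mid x_B)$. By \eqref{eq:var} and Lemma \ref{lem:gradient},
\begin{equation}\label{eq:jac}
\|\nabla(a\cdot b^B)\|_\lambda\le C_2\Theta_\tau\|a\|_\lambda.
\end{equation}

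The function $u\mapsto\cosh(c\sqrt u)$ is convex, and $Z_R$ is a maximum of at most $Cd^R$ variables $z_e$. So Lemma \ref{lem:exp} gives $\E\exp(c\Theta_\tau)\le Cd^R$. Consequently
\begin{equation}\label{eq:theta}
\|\Theta_\tau\|_{L^4(\mu_\tau)}\le CR,\qquad\E\exp(\kappa\Theta_\tau)\le(Cd^R)^{\kappa/c}\quad(0\le\kappa\le c).
\end{equation}

For $\tau$ between $s$ and $t$, let $f_\tau=f\circ\Phi^B_{\tau,t}$. It solves $\partial_\tau f_\tau+b^B\cdot\nabla f_\tau=0$. Along a trajectory of $b^B$, its gradient $a$ satisfies $\dot a=-\nabla(a\cdot b^B)$, where $a$ is held constant on the right. By \eqref{eq:jac} and Gr\"onwall's inequality,
$$\|\nabla f_\tau(x)\|_\lambda\le C_f\exp\Big(C_2\Big|\int_\tau^t\Theta_u(\Phi^B_{\tau,u}x)\,du\Big|\Big).$$
If $x$ has law $\mu_\tau$ on $B$, then $\Phi^B_{\tau,u}x$ has law $\mu_u$ on $B$. Choose $\eta$ with $4C_2\eta\le c$ and $d^{C_2\eta/c}\le\lambda^{1/2}$. Jensen's inequality in $u$ and \eqref{eq:theta} then show that $\|\nabla f_\tau\|_\lambda$ has $L^4(\mu_\tau)$-norm at most $C_f\lambda^{R/2}$.

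Finally,
$$f\circ\Phi^\Lambda_{s,t}-f\circ\Phi^B_{s,t}=\int_s^t\frac d{d\tau}\big(f_\tau\circ\Phi^\Lambda_{s,\tau}\big)\,d\tau=\int_s^t\big((b^\Lambda-b^B)\cdot\nabla f_\tau\big)\circ\Phi^\Lambda_{s,\tau}\,d\tau.$$
The vector $a=\nabla f_\tau$ depends only on $x_B$, so
$$(b^\Lambda-b^B)\cdot a=\E[a\cdot b^N\mid x_\Lambda]-\E[a\cdot b^N\mid x_B].$$
By \eqref{eq:var}, \eqref{eq:theta}, and Cauchy--Schwarz, its $L^2(\mu_\tau)$-norm is at most $C\lambda^{-R}\cdot R\cdot C_f\lambda^{R/2}$. Since $\Phi^\Lambda_{s,\tau}$ carries $\mu_s$ to $\mu_\tau$ on $\Lambda$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Let $s,t\in I$ with $|s-t|\le\eta$. Our construction satisfies $\Phi^{g\Lambda}_{s,t}(g\cdot x)=g\cdot\Phi^\Lambda_{s,t}(x)$. So Proposition \ref{prop:cauchy} shows that, for every $g\in G$, the $g$-coordinate of $\Phi^\Lambda_{s,t}$ converges in $\mu_s$-probability along the directed set of all finite subtrees. This directed set is invariant under translation. Hence the limit $\Phi_{s,t}:M^G\to M^G$ is $G$-equivariant almost everywhere. It carries $\mu_s$ to $\mu_t$.

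The law of $(x_\Lambda,\Phi^\Lambda_{s,t}x)$ under $\mu_s$ equals the law of $(\Phi^\Lambda_{t,s}y,y_\Lambda)$ under $\mu_t$. Passing to the limit, $(x,\Phi_{s,t}x)$ and $(\Phi_{t,s}y,y)$ have the same law. Therefore $\Phi_{s,t}$ is an isomorphism with inverse $\Phi_{t,s}$.

Since $t_0$ was arbitrary, the isomorphism class of $G\acts(M^G,\mu_t)$ is locally constant on $[0,1]$, and hence constant. At $t=0$ it is the Bernoulli shift with atomless base $(M,\pi)$, which is isomorphic to $\U$.
\end{proof}

\section{Sources and limits of the proof}\label{sec:discuss}

The closest earlier results are the factor maps onto the Ising chain in \cite{NSZ22,OAI1}. The approach introduced in \cite{NSZ22} reveals the spins gradually through Gaussian noise, so it requires control of the chain under the resulting random external fields. We avoid external fields by weakening the interaction, which preserves non-reconstruction. In a related spirit, \cite{SA26} uses simulated annealing to sample spin systems on random regular graphs, under hypotheses that include our two.

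Several tools are borrowed. Transporting measures by solving a continuity equation goes back to Moser \cite{Mo65}. Approximating an infinite-dimensional vector field by its conditional expectations is a method of Cruzeiro \cite{C83}. The linearization in Lemma \ref{lem:decay} is familiar from the work of Janson and Mossel \cite{JM04}, and Lemma \ref{lem:poincare} adapts \cite{MSW04}. The passage from $L^2$ to $L^1$ in Lemma \ref{lem:L1} follows Ledoux's proof of Buser's inequality \cite{Le04}. Splitting paths into inward and outward parts, as in Lemma \ref{lem:gradient}, is modeled on Haagerup's inequality \cite{H79}. The changes of basis in Section \ref{sec:reduce} are holographic transformations in the sense of Valiant \cite{V08}.

The main new ingredient is Proposition \ref{prop:block}. Non-reconstruction concerns typical configurations, and rare boundary conditions may influence a vertex from arbitrarily far away. Inequality \eqref{eq:count} shows that any set of such configurations has large perimeter compared with its measure. Its mass can therefore be moved by a uniformly small velocity. This uniformity gives the exponential moments of Lemma \ref{lem:exp}, and these offset the exponential growth of the tree in Proposition \ref{prop:cauchy}.

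Our flows need continuous coordinates, and this is why $\U$ appears in Theorem \ref{thm:finite}. If it could be cancelled, then the chains in that theorem would be classified by Bowen's $f$-invariant \cite{B10}. We also do not treat chains exactly on the Kesten--Stigum bound or finite-state chains without a safe symbol, and we prove no converse for reconstructible chains below the bound.

\end{document}
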